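\documentclass[a4paper,11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\setlist[enumerate]{label=(\alph*),topsep=3pt,itemsep=2pt}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}\newcommand{\bG}{\mathbb G}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}\newcommand{\p}{\mathfrak p}\newcommand{\q}{\mathfrak q}
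\newcommand{\fP}{\mathfrak P}\newcommand{\fI}{\mathfrak I}
\newcommand{\NN}{\mathrm N}\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\sgn}{sgn}

\title{The equivariant Tamagawa Number Conjecture\\ for abelian extensions of complex cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the minus part of the equivariant Tamagawa number conjecture at $s=0$ for all finite abelian extensions of complex cubic fields. The result is unconditional and holds at every prime, including $2$. The required Euler system is constructed from line bundles on a real three-dimensional torus, and the descent uses neither $\mu$-invariants nor the Gross--Kuz'min conjecture.
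\end{abstract}

\section{Introduction}

Let $K/k$ be a finite abelian extension of number fields with group $G$. The \textit{equivariant Tamagawa Number Conjecture} (eTNC) of Burns and Flach \cite{BF01} for the pair $(h^0(\Spec K),\Z[G])$ describes the leading terms at $s=0$ of the $L$-functions of $K/k$ up to a unit of $\Z[G]$. Among its consequences are the conjectures of Stark, of Rubin, and of Mazur--Rubin and Sano (see \cite{BKS}).

For $k=\Q$ it is a theorem of Burns and Greither \cite{BG} and Flach \cite{Fl}. For imaginary quadratic $k$, Bullach and Hofer \cite[Thm.~B]{BH}, extending work of Bley \cite{Bl}, proved its $p$-part if $p$ splits in $k$, if $p\nmid[K:k]$, or if a $\mu$-invariant vanishes. Bullach and Burns \cite{BB} have since covered all $p>3$. For CM extensions of totally real fields, the minus part is due to Dasgupta, Kakde and Silliman \cite{DKS}. These results rest on cyclotomic units, elliptic units and Stickelberger elements. Over other base fields, the results of \cite{BB} and \cite{BBDS} assume the integrality of Rubin--Stark elements.

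Here we treat the next class of base fields with exactly one complex place. Let $k$ be a complex cubic field and let $c$ be complex conjugation at its real place. If $K$ is totally imaginary, put $\Z[G]^-=\Z[G]/(1+c)$. The characters of this ring are precisely those whose $L$-function has a simple zero at $s=0$, apart from the trivial character. Over an imaginary quadratic field all non-trivial characters are of this kind.

\begin{thmintro}\label{A}
Let $K/k$ be a finite abelian extension with group $G$, with $K$ totally imaginary.
\begin{enumerate}
\item If $k$ is a complex cubic field, then $\mathrm{eTNC}(h^0(\Spec K)^-,\Z[G]^-)$ holds.
\item If $k$ is an imaginary quadratic field, then $\mathrm{eTNC}(h^0(\Spec K),\Z[G])$ holds.
\end{enumerate}
\end{thmintro}

Part (a) is our main result. Part (b) contains \cite[Thm.~B]{BH} and comes out of the same argument. We include it because the proof of (a) uses it at all primes.

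\begin{thmintro}\label{B}
Let $K$ be a totally imaginary finite abelian extension of a complex cubic field $k$, and let $K^+$ be the subfield fixed by $c$.
\begin{enumerate}
\item If $K^+\subseteq k(\mu_m)$ for some $m$, then the full conjecture $\mathrm{eTNC}(h^0(\Spec K),\Z[G])$ holds.
\item The Rubin--Stark Conjecture holds for $K/k$. The Mazur--Rubin--Sano Conjecture holds for $K'/K/k$ whenever $K'/k$ is a finite abelian extension containing $K$.
\end{enumerate}
\end{thmintro}

For example, (a) applies to the compositum of any totally imaginary quadratic extension of $k$ with any real abelian field. One would like to have the full conjecture for every $K$, and we do not prove this. The $L$-functions of non-trivial even characters have double zeroes, and outside the situation of Theorem~\ref{B}\,(a) our method does not even give Stark's rationality conjecture for them.

The first half of the proof provides a substitute for elliptic units. Write $\varepsilon_{K,S}$ for the Rubin--Stark element at the complex place. For $\alpha\in\cO_k$ let $P_\alpha\in\Z[X]$ be the characteristic polynomial of $\alpha$ on $\bigoplus_{j=0}^3\mathrm{Sym}^j_\Z\,\cO_k$, and let $\sigma_\alpha$ be the Artin symbol of $(\alpha)$.

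\begin{thmintro}\label{C}
Let $K/k$ be as in Theorem~\ref{B}, and let $S$ be a finite set of primes that contains the ramified ones. If $\alpha\in\cO_k$ is prime to $S$ and positive at the real place, then $P_\alpha(\sigma_\alpha)\,\varepsilon_{K,S}$ is the image of a unit of $K$.
\end{thmintro}

Bergeron, Charollois and Garc\'ia \cite{BCG} conjectured that such units are given by values of the elliptic gamma function, and proved a limit formula for these values. Zhang \cite{Zh} has treated cyclotomic extensions of $k$. Our construction is modelled on \cite{BCG}, and Proposition~\ref{limit} is a version of their formula. We phrase it in terms of the bundles that underlie periodic monopoles (cf.\ \cite{Mo}).

The idea of proving algebraicity by combining finite polynomial identities with valuation estimates is due to Radchenko and Wheeler \cite{RW}, who treat real quadratic fields. Our identity is a Lefschetz formula, and a finite analogue of the inversion formula of Spiridonov and Warnaar \cite{SW}.

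In the second half we measure the failure of the eTNC by a function $\lambda$ on characters. As in \cite{BBDS} and \cite{BB}, the class number formula reduces the problem to the integrality of $\lambda$. We add tamely ramified variables until the possible poles of $\lambda$ have codimension two, so that there are none. The auxiliary primes are chosen as in the theory of Kolyvagin systems \cite{MR}, and limits are formed with an ultrafilter, as in \cite{Sw}.

Section~\ref{s2} defines $\lambda$ and bounds its denominators. Section~\ref{s3} contains the analysis, and Section~\ref{s4} deduces Theorem~\ref{C} from it. Section~\ref{s5} sets up the tame families, and Section~\ref{s6} proves Theorems~\ref{A} and~\ref{B}.

\medskip\noindent\textbf{\sffamily Notation}\ \textit{Arithmetic.}
The field $k\subset\C$ is imaginary quadratic or complex cubic, and its extensions are taken inside $\C$. We put $\cG=\Gal(k^{\mathrm{ab}}/k)$, write $k(\ff)$ for the narrow ray class field modulo $\ff$, and write $\sigma_\fc$ for the Artin symbol of an ideal $\fc$. The set of primes above $p$ is $S_p$, and $\cyc$ is the $p$-adic cyclotomic character.

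In the cubic case, $\alpha'$ is the real image of $\alpha\in k$. We call $\alpha$ \textit{positive} if $\alpha'>0$, and a character $\chi$ \textit{odd} if $\chi(c)=-1$. In the quadratic case all characters count as odd, and $c$ and the superscript $-$ are to be ignored.

\textit{Algebra.} $\Fitt$ is the initial Fitting ideal, $M^-=M/(1+c)M$, and $\mathbf 1[\,\cdot\,]$ is $1$ or $0$ according as the enclosed condition holds or not.

\section{Rubin--Stark elements}\label{s2}

Fix a prime $p$ and an isomorphism $\C\cong\C_p$. Let $K/k$ be finite abelian with group $G$, and let $S$ be a finite non-empty set of primes containing the ramified ones. We write $\varepsilon_{K,S}\in\R\otimes\cO_{K,S}^\times$ for the Rubin--Stark element of rank one attached to $S\cup S_\infty$ and the complex place of $k$ (see \cite[\S\,2]{BH}). In the cubic case it is the element of $\R\otimes\cO_K^\times$ that is killed by $1+c$ and satisfies
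\begin{equation}\label{stark}
\log|\sigma\varepsilon_{K,S}|^2=-\zeta_S'(\sigma,0)\qquad(\sigma\in G).
\end{equation}

For a finite set $T$ of primes outside $S$, let $C_{K,S,T}$ be the $p$-completed Weil-\'etale complex for $S\cup S_\infty$ and $T$ of \cite[\S\,2]{BKS}, normalised as in \cite[\S\,3.1]{BH}. It is perfect over $\Z_p[G]$ and acyclic outside degrees $0$ and $1$, and its $H^0$ is $U_{K,S,T}=\Z_p\otimes\cO_{K,S,T}^\times$. The zeta element of \cite[\S\,3]{BKS} is a basis of the determinant of this complex multiplied by some $\lambda_K\in\C_p[G]^\times$.

The eTNC asserts that $\lambda_K\in\Z_p[G]^\times$ for all $p$ and all isomorphisms $\C\cong\C_p$. Its minus part asserts that the image $\lambda_K^-$ is a unit of $\Z_p[G]^-$.

The coset $\lambda_K\Z_p[G]^\times$ is independent of $S$ and $T$ and compatible with passage to subfields \cite[Prop.~3.4]{BKS}. By compactness we can choose the $\lambda_K$ themselves compatibly, and we put $\lambda(\chi)=\chi(\lambda_K)$. The analytic class number formula for $K$ gives
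\begin{equation}\label{cnf}
\prod_{\chi\in\widehat G}\lambda(\chi)\in\Z_p^\times .
\end{equation}

Now let $K$ be totally imaginary. Let $\cH_{K,S}$ be the kernel of the surjection from $H^1(C_{K,S,\varnothing})$ to the free $\Z_p$-module on the infinite places of $K$. The standard properties of the complex (\cite[\S\,2]{BKS}, \cite[\S\,3]{BF98}) give the following.
\begin{enumerate}[label=(H\arabic*),leftmargin=3em]
\item $\cH_{K,S}$ is an extension of the module of $\Z_p$-divisors of degree zero above $S$ by the $p$-part of the $S$-class group of $K$.
\item $\cH_{K',S}\otimes_{\Z_p[\Gal(K'/k)]}\Z_p[G]\cong\cH_{K,S}$ if $K'\supseteq K$ is abelian over $k$ and unramified at the primes outside $S$.
\item For $\q\notin S$ there is an exact sequence $\cH_{K,S}\to\cH_{K,S\cup\{\q\}}\to\Z_p[G]/(1-\Frob_\q)\to0$.
\item If $S\supseteq S_p$, then $\cH_{K,S}\cong H^2(\cO_{K,S},\Z_p(1))$.
\end{enumerate}

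Let $\mathfrak j\subseteq\Z_p[\cG]$ be the ideal generated by the elements $\sigma-\cyc(\sigma)$. In the quadratic case put $\fa=\mathfrak j$. In the cubic case, approximation by positive elements of $\cO_k$ defines $\sigma_\alpha\in\cG$ and $P_\alpha\in\Z_p[X]$ for all $\alpha\in\widehat\cO_k^\times$, and we let $\fa$ be generated by the $P_\alpha(\sigma_\alpha)$. In both cases put $\fb=\fa\mathfrak j$. The next lemma uses Theorem~\ref{C}, whose proof does not depend on it.

\begin{lem}\label{denom}
\begin{enumerate}
\item No odd character of finite order vanishes on $\fb$. If $\sigma$ lies in the subgroup of $\cG$ generated by the inertia groups above $p$, then $\fb$ contains a monic polynomial in $\sigma$ over $\Z_p$.
\item One has $\fb\cdot\Fitt_{\Z_p[G]^-}(\cH_{K,S}^-)\cdot\lambda_K^-\subseteq\Z_p[G]^-$.
\end{enumerate}
\end{lem}

\begin{proof}
Both claims in (a) are clear for $\mathfrak j$, so consider $\fa$ in the cubic case. Every $\sigma$ as in the second claim is some $\sigma_\alpha$. For the first claim, note that $-1\in\widehat\cO_k^\times$ gives $\sigma_{-1}=c$. Take $\alpha\in\widehat\Z^\times$ close to $-1$ with $\alpha_p$ of infinite order. Then $\chi(\sigma_\alpha)=-1$, whereas the roots of $P_\alpha$ are $1,\alpha_p,\alpha_p^2,\alpha_p^3$.

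For (b) let $a\in\fa$. Then $a\varepsilon_{K,S}$ is the image of an element of $U_{K,S,\varnothing}$. This holds by \cite[Ch.~IV, Prop.~3.9]{Ta} in the quadratic case, and by Theorem~\ref{C} and continuity in the cubic case. Take $T=\{\q\}$ with $\q$ of large residue characteristic, and put $\delta_T=1-\NN\q\Frob_\q^{-1}$. Then $a\delta_T\varepsilon_{K,S}\in U_{K,S,T}$.

Let $H$ be the kernel of the surjection $H^1(C_{K,S,T})\to\Z_p[G]$ given by the complex place of $k$. By \cite[\S\,5.4 and Thm.~5.14]{BKS} there is an exact sequence
\[
0\to U_{K,S,T}\to\Z_p[G]^{n+1}\to\Z_p[G]^n\to H\to0
\]
in which the coordinates of $\delta_T\varepsilon_{K,S}$ are, up to units, $\lambda_K$ times the maximal minors of the middle map. Hence $a\lambda_K\Fitt(H)\subseteq\Z_p[G]$. In the cubic case this ideal is killed by $1+c$, so it lies in $(1-c)\Z_p[G]$.

The module $H$ has a filtration whose graded pieces are a quotient of $\Z_p[G]/(\delta_T)$, the module $\cH_{K,S}$ and, in the cubic case, $\Z_p[G]/(1-c)$. In $\Z_p[G]^-$ the element $1-c=2$ can be cancelled. Therefore $a\delta_T\Fitt(\cH_{K,S}^-)\lambda_K^-\subseteq\Z_p[G]^-$. By Chebotarev's theorem the $\delta_T$ generate the image of $\mathfrak j$.
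\end{proof}

\section{Line bundles on a three-dimensional torus}\label{s3}

In this section and the next, $k$ is complex cubic. We embed $k$ in $\C\times\R$ by $\alpha\mapsto(\alpha,\alpha')$ and use coordinates $v=(z,t)$. For a fractional ideal $L$ put $\T=\T_L=(\C\times\R)/L$.

Let $\eta_0$ be the fundamental unit with $\eta_0'>1$. The letter $\eta$ always denotes a power $\eta_0^n$ with $n\geq1$. Its fixed points on $\T$ form the finite group $\T^\eta=(\eta-1)^{-1}L/L$.

\subsection{Multipliers}

A \textit{divisor} is a finitely supported function $D\colon k/L\to\Z$, with support $|D|$. We call it \textit{balanced} if $\sum D(u)=0$ and $\sum D(u)u=0$. Let $\mathscr O$ be the sheaf on $\T$ of functions that are holomorphic in $z$ and locally constant in $t$.

\begin{definition}
A \textit{bundle with divisor $D$} is an invertible $\mathscr O$-module $\cL$ on $\T\setminus|D|$ with the following property. Near each point $u$, in coordinates centred at $u$, it has a frame $e_+$ off the half-line $\{z=0,\,t\leq0\}$ and a frame $e_-$ off $\{z=0,\,t\geq0\}$ such that $e_-=z^{D(u)}e_+$.
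\end{definition}

The orders of a meromorphic section in these frames satisfy $\ord_+=\ord_-+D(u)$. The frames define an \textit{upper} and a \textit{lower} fibre at $u$. Tensor products add divisors, where a bundle is always extended over points of multiplicity zero. Pull-back along $g(v)=\beta v+b$, with $\beta\in k^\times$ and $b\in k$, replaces $D$ by $\sgn(\beta')g^*D$.

A \textit{lift} of an automorphism $g$ is an isomorphism $\Phi\colon\cL\to g^*\cL$. A lift of $\eta$ acts on the upper fibre at $x\in\T^\eta$ by a scalar $F(x)$, the \textit{multiplier}. It acts on the lower fibre by $\eta^{-D(x)}F(x)$.

Fix a linear form $a$ on $\C\times\R$ with $a(L)=\Z$. On $k$ it has the shape $\mathrm{Tr}(\beta\,\cdot)$ with $\beta\neq0$, so after a change of sign it is strictly increasing in $t$. Then $\Lambda=L\cap\ker a$ is a lattice in $\C$. Put $\cE=\C/\Lambda$ and fix $\delta\in L$ with $a(\delta)=1$. This is a non-torsion point of $\cE$. For $z\in k$ we write $a(z)=a(z,z')$.

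\begin{lem}\label{exist}
Every balanced $\eta$-invariant divisor $D$ is the divisor of a bundle with a lift of $\eta$. The multiplier $F$ is determined by $D$ up to a constant and a character of $\T^\eta$.
\end{lem}

\begin{proof}
Write $D=\sum n_i[u_i]$ with $u_i\in k$ and $\sum n_iu_i=0$. Let $f$ be an elliptic function on $\cE$ with divisor $\sum n_i[u_i]$, and put
\[
o(z,t)=\sum_{i\,:\,z\in u_i+L}n_i\big(\mathbf 1[t>z']-\mathbf 1[a(z)\leq a(u_i)]\big).
\]
On a compact set, the terms with $|z'|$ large vanish, so $o$ is supported on finitely many vertical lines. It is $\Lambda$-invariant, it jumps by $D(z)$ at $t=z'$, and $o(v+\delta)-o(v)=\ord_zf$. The local meromorphic functions $\varphi(z)$ with $\ord_z\varphi+o(z,t)\geq0$ therefore form a bundle on $\C\times\R$. Let $\Lambda$ act on it by translation and $\delta$ by $\varphi\mapsto f(z)\varphi(z+\delta)$. The quotient is a bundle $\cL$ on $\T$ with divisor $D$.

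A bundle with divisor $0$ is an $L$-equivariant holomorphic line bundle on $\C$. Its quotient on $\cE$ is invariant under translation by $\delta$, so has degree zero. It thus has a frame $e$ on $\C$ on which $\Lambda$ acts by a character. The ratio $\delta^*e/e$ is entire and elliptic, hence constant. So the bundle is the flat bundle $\mathscr O(\xi)$ of a homomorphism $\xi\colon L\to\C^\times$. It is trivial exactly if $\xi(\mu)=\exp(b\mu)$ for some $b\in\C$.

In particular $\eta^*\cL\otimes\cL^{-1}\cong\mathscr O(\xi)$ for some $\xi$. Choose $\xi_1$ with $\xi_1\circ(\eta-1)=\xi^{-1}$. Then $\cL\otimes\mathscr O(\xi_1)$ has a lift of $\eta$.

Two bundles with lifts differ by some $\mathscr O(\xi)$ for which $\xi\circ(\eta-1)$ is an exponential. Changing $\xi$ by an exponential, we may assume $\xi\circ(\eta-1)=1$. Lifts are unique up to a constant, and the obvious one has multiplier $\xi((\eta-1)x)^{\pm1}$, which is a character of $\T^\eta$.
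\end{proof}

For balanced divisors $D,E$ supported on $\T^\eta$ we can therefore define
\[
\langle D,E\rangle=\langle D,E\rangle_{L,\eta}=\prod_xF(x)^{E(x)}\in\C^\times .
\]
This pairing is bimultiplicative. By pull-back, it is unchanged if $D$ and $E$ are translated by the same point of $\T^\eta$, or if $D$, $E$ and $L$ are multiplied by the same positive element of $k$. Pull-back by $-1$ exchanges upper and lower fibres, so
\begin{equation}\label{odd}
\langle[-1]D,[-1]E\rangle=\eta^{\sum_uD(u)E(u)}\,\langle D,E\rangle^{-1}.
\end{equation}

\subsection{A limit formula}

For $0\neq x\in\T_L^\eta$ put $Z_L(x,s)=\sum_{\mu\in(x+L)/\eta^\Z}\sgn(\mu')|\NN\mu|^{-s}$.

\begin{prop}\label{limit}
One has $Z_L(x,0)=0$. For a suitable real number $Z_L'(0,0)$, depending only on $L$ and $\eta$, one has
\[
\log|\langle D,E\rangle|^2=-\tfrac12\sum_{x,u}E(x)D(u)\,Z_L'(x-u,0).
\]
\end{prop}

\begin{proof}
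Let $\cL$ be a bundle with divisor $D$ and a lift of $\eta$. For $y>0$ put $r_y=(|z|^2+y^2t^2)^{1/2}$ and $\Delta_y=4\partial_z\partial_{\bar z}+y^{-2}\partial_t^2$. The function $\log(r_y+yt)$ is harmonic, and $(r_y+yt)(r_y-yt)=|z|^2$. So $\cL$ has hermitian metrics for which
\[
\rho_u=\log\|e_+\|^2+D(u)\log(r_y+yt)
\]
is smooth at every $u$. For such a metric, $\Delta_y\log\|e\|^2$ is independent of the local frame $e$ and smooth on $\T$. Solving a Laplace equation gives a metric $\|\cdot\|_y$, unique up to a scalar, for which this function is constant. We choose it smoothly in $y$.

The function $H_y=y\partial_y\log\|e\|_y^2$ is well defined on $\T\setminus|D|$, and $H_y+D(u)yt/r_y$ is smooth at $u$. Differentiation in $y$ shows that $\Delta_yH_y-2y^{-2}\partial_t^2\log\|e\|_y^2$ is constant. Hence $\Delta_y^2H_y=0$ off $|D|$.

Consider the Epstein series $Q_y(v,s)=\sum_{(z,t)\in v+L}yt\,r_y^{-1-3s}$. It continues to an entire function of $s$. It is smooth for $v\notin L$, and smooth near $0$ after removal of the singular term. Moreover
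\[
\Delta_y^2Q_y=3s(3s+3)(3s+1)(3s-2)\sum yt\,r_y^{-5-3s},
\]
and the last series converges absolutely at $s=0$. Thus $H_y+\sum_uD(u)Q_y(\cdot-u,0)$ is smooth and biharmonic on $\T$, hence constant.

Put $\vartheta=\eta'/|\eta|=|\eta|^{-3}$. As $r_y(\eta v)=|\eta|r_{\vartheta y}(v)$, the lift of $\eta$ pulls $\|\cdot\|_1$ back to a multiple of $\|\cdot\|_\vartheta$. For $x\in\T^\eta\setminus|D|$ we obtain, up to constants independent of $x$,
\[
\log|F(x)|^2=\int_1^\vartheta H_y(x)\frac{dy}y=-\sum_uD(u)\int_1^\vartheta Q_y(x-u,0)\frac{dy}y .
\]
For $x\in|D|$ we argue with $\rho_x$ in place of $\log\|e\|^2$. The result is the same, except that the term $u=x$ becomes $D(x)$ times a number depending only on $L$ and $\eta$.

Finally, for $x\neq0$, unfolding gives
\[
\int_1^\vartheta y^sQ_y(x,s)\frac{dy}y=\frac{\Gamma(\frac{1+s}2)\Gamma(s)}{2\Gamma(\frac{1+3s}2)}\,Z_L(x,s).
\]
So $Z_L(x,0)=0$, and the value of the integral at $s=0$ is $\frac12Z_L'(x,0)$.
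\end{proof}

\subsection{A trace relation}

Call a divisor \textit{elementary} if it has the form $[u_1]+[u_2]-[u_3]-[u_4]$ with $u_1+u_2=u_3+u_4$. Given a lift of $\eta$, we write $F_d$ for the multiplier of its $d$-th power, which is a function on $\T^{\eta^d}$.

\begin{prop}\label{trace}
Let $\cL$ be a bundle with elementary divisor $D$ and a lift of $\eta$. Let $s\in\T^\eta$ and $\iota(v)=s-v$, and suppose that $\iota^*D\neq D$. Then
\[
\frac1{1-\eta}\sum_{x\in\T^\eta}\eta^{e(x)}F(x)F(s-x)=\frac1{1+\eta}\sum_{x+\eta x=s}F^\flat(x),
\]
where $e(x)\in\Z$ and $F^\flat(x)^2\in\eta^\Z F_2(x)F_2(s-x)$.
\end{prop}

Both sides will be Lefschetz numbers for $\cL\otimes\iota^*\cL$. To begin with, let $\cN$ be any bundle whose divisor $\nu$ is non-zero of degree zero. We regard $\nu$ as an $L$-periodic function on $\C$ that vanishes outside $k$, and we put $n_\nu=\frac12\sum_{u\in k/L}|\nu(u)|$.

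For irrational $q$, the restriction of $\cN$ to the plane $a=q$ is a holomorphic line bundle $\cN_q$ on $\cE$. Continuation along vertical lines identifies its rational sections with the $\Lambda$-invariant meromorphic sections of $\cN$ on $\C\times\R$. Such a section is regular for $\cN_q$ at $z\in k$ if $\ord_+\geq0$ when $a(z)<q$, and if $\ord_-\geq0$ when $a(z)>q$.

For $J=[q_1,q_2]$ put $\cN_J=\cN_{q_1}+\cN_{q_2}$. This line bundle grows with $J$. Its degree increases by $n_\nu$ when $J$ is lengthened by $1$ at either end. Put
\[
\cA=\bigcup_JH^0(\cE,\cN_J),\qquad\cA'=\bigcup_JH^0(\cE,(\cN^{-1})_J),
\]
and let $\tau$ be pull-back by $v\mapsto v+\delta$ on these spaces.

Fix $J$ so large that $\cN_J$ and $(\cN^{-1})_J$ have positive degree. Their exterior tensor product on $\cE\times\cE$ then has no $H^1$. So it has a section $\Omega(z,w)$ with a simple pole along the diagonal, of polar part $1/(z-w)$ under the pairing of $\cN$ with $\cN^{-1}$. The polar part is invariant under $\tau\otimes\tau$, whence
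\[
B=(\tau\otimes\tau-1)\Omega\in\cA\otimes\cA'.
\]

Let $g(v)=\beta v+b$ with $\beta=\pm\eta$ and $b\in k$, and let $\Phi$ be a lift of $g$ to $\cN$. For $\varphi\in\cA$ and $\varphi'\in\cA'$, pairing $\Phi\varphi$ with $g^*\varphi'$ gives a meromorphic function $\omega=[\varphi\otimes\varphi']_g$ on $\C$. It is periodic under $\Lambda_g=\Lambda\cap\beta^{-1}\Lambda$, which has rank one. The function
\[
h(z)=a(gv)/\beta'-a(v)
\]
is independent of $t$, real affine, non-constant and $\Lambda_g$-invariant. Its level sets are thus circles in $\C/\Lambda_g$.

The function $\omega$ is regular where $\nu=0$. Where $\nu(z)>0$ we have $\ord_+\varphi\geq0$ and $\ord_-g^*\varphi'\geq0$. A pole there requires both $\ord_-\varphi<0$ and $\ord_+g^*\varphi'<0$. The first condition bounds $a(z)$ from above, and the second bounds $a(gz)/\beta'$ from below. So $h$ is bounded below on the poles with $\nu>0$. Likewise it is bounded above on those with $\nu<0$.

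For generic $h_0$ the sum in
\[
\oint\omega=\frac1{2\pi i}\int_{h=h_0}\omega\,dz+\sum_{z\in\C/\Lambda_g}\big(\mathbf 1[\nu(z)<0]-\mathbf 1[h(z)<h_0]\big)\Res_z\omega
\]
is therefore finite. Here the circle is oriented as the boundary of $\{h<h_0\}$. By the residue theorem $\oint\omega$ is independent of $h_0$, and so it is unchanged when $\omega$ is translated by an element of $L$.

Translation by $\mu\in L$ replaces $\varphi\otimes\varphi'$ by $\tau^{a(\mu)}\varphi\otimes\tau^{a(\beta\mu)}\varphi'$. The pairs $(a(\mu),a(\beta\mu))$ form a subgroup $\bar L$ of finite index in $\Z^2$. We obtain a linear form
\[
I_g(\varphi\otimes\varphi')=\sum_{(i,j)\in\Z^2/\bar L}\oint[\tau^i\varphi\otimes\tau^j\varphi']_g
\]
that is invariant under $\tau$ in each factor.

\begin{lem}\label{lefschetz}
One has $I_g(B)=(\beta-1)^{-1}\sum_x\Phi_x$. Here $x$ runs over the fixed points of $g$ on $\T$, and $\Phi_x$ is the scalar by which $\Phi$ acts on the lower fibre if $\nu(x)\geq0$, and on the upper fibre otherwise.
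\end{lem}

\begin{proof}
Put $\omega_{i,j}=[(\tau^i\otimes\tau^j)\Omega]_g$ and $h_{i,j}(z)=h(z)-i+j/\beta'$, and define
\[
\rho(z,i,j)=\big(\mathbf 1[\nu(z)<0]-\mathbf 1[h_{i,j}(z)<h_0]\big)\Res_z\omega_{i,j}.
\]
Let $\mu\in L$ act by $(z,i,j)\mapsto(z-\mu,i+a(\mu),j+a(\beta\mu))$. This preserves $\omega_{i,j}(z)$, $h_{i,j}(z)$ and $\rho$. In particular, $Y_{i,j}=\frac1{2\pi i}\int_{h_{i,j}=h_0}\omega_{i,j}\,dz$ depends only on $(i,j)$ modulo $\bar L$. Moving one contour gives
\[
\oint(\omega_{i+1,j+1}-\omega_{i,j})=Y_{i+1,j+1}-Y_{i,j}+\sum_{z\in\C/\Lambda_g}\big(\rho(z,i+1,j+1)-\rho(z,i,j)\big).
\]
The terms $Y$ cancel in the sum over $\Z^2/\bar L$. What remains is a finite sum over the $L$-orbits of triples $(z,i,j)$.

Fix $z$ in a set of representatives of $\C/L$, fix $j-i$, and sum over $i\in\Z$. The sum telescopes. As $|\beta'|>1$, we have $h_{i,j}(z)\to\mp\infty$ for $i\to\pm\infty$. The result is therefore $-\Res_z\omega_{i,j}$, taken for $i\gg0$ if $\nu(z)\geq0$ and for $i\ll0$ if $\nu(z)<0$.

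For $i\gg0$, the bundles $\cN_J$ at $z+i\delta$ and $(\cN^{-1})_J$ at $gz+j\delta$ are generated by lower frames. For $i\ll0$ they are generated by upper frames.

Suppose that $\beta'>0$ or $\nu(z)=0$. Then $\Phi$ pairs these frames to a unit. So $\omega_{i,j}$ is regular at $z$ unless $z+i\delta\equiv gz+j\delta$ modulo $\Lambda$. This happens for exactly one value of $j-i$ if $z$ represents a fixed point $x$ of $g$, and never otherwise. The residue is then $\Phi_x/(1-\beta)$.

Suppose that $\beta'<0$ and $\nu(z)\neq0$. Then $\nu(gz)=-\nu(z)$, so $z$ is not a fixed point. Now $\Phi$ exchanges upper and lower frames, and the two frames in question pair to a function that vanishes to order $|\nu(z)|$. There is no residue.
\end{proof}

Now take $\cN=\cL\otimes\iota^*\cL$ as in Proposition~\ref{trace}, so that $\nu=D-\iota^*D$. Exchanging the two factors gives a lift of $\iota$. We represent $s$ by an element of $k$, so that $\iota^*$ acts on $\cA$ and $\cA'$.

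\begin{lem}\label{scalar}
One has $(\iota^*-1)\cA\subseteq(\tau-1)\cA$, and similarly for $\cA'$.
\end{lem}

\begin{proof}
Replacing $\cL$ by $\cL^{-1}$ exchanges the two claims, so we treat $\cA$. Since $\nu\neq0$, we have $D\neq0$ and $s\neq u_1+u_2$ in $\T$. Hence $\iota$ cannot exchange two distinct points at which $D$ has the same sign. Also, a point of $|D|$ fixed by $\iota$ has multiplicity $\pm1$. If there are $m$ such points, it follows that $n_\nu=4-m$.

At a fixed point $u$ of $\iota$, the bundle $\cN$ has the frame $z^{D(u)}e_+\otimes\iota^*e_+$, so $\iota$ acts on its fibre by $(-1)^{D(u)}$. The sum of these signs over the eight fixed points is $8-2m=2n_\nu$. Four of the points are the fixed points of $\iota$ on $\cE$. The other four are those of $\iota_1(z)=s+\delta-z$. Let $\epsilon$ and $\epsilon_1$ be the corresponding sums of signs.

Take $q$ large and irrational, and put
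\[
J_0=[\tfrac12a(s)-q,\ \tfrac12a(s)+q],\qquad J_1=[\tfrac12a(s)+1-q,\ \tfrac12a(s)+q].
\]
Then $\cN_{J_0}$ is $\iota$-stable, of degree $d$ say, and its subsheaf $\cN_{J_1}$ is $\iota_1$-stable of degree $d-n_\nu$. The holomorphic Lefschetz formula on $\cE$ gives
\[
\dim H^0(\cN_{J_0})^\iota+\dim H^0(\cN_{J_1})^{\iota_1}=\frac d2+\frac\epsilon4+\frac{d-n_\nu}2+\frac{\epsilon_1}4=d.
\]

A section in both spaces is $L$-invariant. If it were non-zero, it would have $\ord_+\neq0$ or $\ord_-\neq0$ along a whole $L$-orbit in the support of $\nu$. It would then have infinitely many zeroes or poles on $\cE$, which is impossible. So $H^0(\cN_{J_0})$ is the direct sum of the two spaces. On the first $\iota^*=1$, and on the second $\iota^*=\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{trace}]
The lifts of $\eta$ and $\iota$ to $\cN$ commute on $\T$. We have $[\varphi\otimes\varphi']_{\iota\eta}=[\varphi\otimes\iota^*\varphi']_\eta$ and $\iota^*\tau=\tau^{-1}\iota^*$, and the functions $h$ for $\eta$ and $\iota\eta$ differ by a constant. By Lemma~\ref{scalar},
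\[
I_{\iota\eta}(B)=I_\eta((1\otimes\iota^*)B)=I_\eta(B).
\]
Evaluate both ends by Lemma~\ref{lefschetz}, and let $F^\flat(x)$ be the scalar for $\iota\eta$ at $x$. The square of the lift of $\iota\eta$ is the lift of $\eta^2$, which gives the claim about $F^\flat(x)^2$.
\end{proof}

\section{Congruences for multipliers}\label{s4}

\subsection{Valuations}

Let $|\cdot|_v$ be a non-archimedean absolute value on $\C$. The pairing $\log|\langle D,E\rangle|_v$ is bilinear and translation invariant, and the balanced divisors span the augmentation ideal of $\R[\T^\eta]$. So the pairing is given by convolution with a function on $\T^\eta$, unique up to a constant. By \eqref{odd} there is a unique odd choice.

Letting $\eta=\eta_0^n$ vary, we obtain an odd function $f_L\colon k/L\to\R$ such that
\begin{equation}\label{potential}
\log|F(x)|_v=n\sum_uD(u)f_L(x-u)+\text{const}\qquad(x\in\T^\eta)
\end{equation}
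for all balanced $D$ supported on $\T^\eta$. For positive $\alpha$ and for $L\subseteq L'$ we have
\begin{equation}\label{distribution}
f_{\alpha L}(\alpha x)=f_L(x),\qquad f_{L'}(x)=\sum_{y\in L'/L}f_L(x+y).
\end{equation}
For the second formula, choose $\eta$ that fixes $x$ and $L'/L$, and pull bundles back along $\T_L\to\T_{L'}$. The difference of the two sides is then constant on $\T_L^\eta$. Being odd, it is zero.

In the next two lemmas we assume the following.
\begin{itemize}
\item[$(*)$] $v$ lies above a prime $\p\mid\eta-1$ of odd residue characteristic $p$, the $p$-part of $\cO_k/(\eta-1)$ is cyclic, and $\NN(1+\eta)>1$.
\end{itemize}
Then $C=\p^{-1}L/L$ is the unique subgroup of order $p$ of $\T^\eta$. A bar denotes reduction at $v$.

\begin{lem}\label{poly}
Let $\cL$ be a bundle with elementary divisor and a lift of $\eta$, and suppose that $|F_2|_v\leq1$ on $\T^{\eta^2}$. Then on every coset of $C\cong\mathbb F_p$ in $\T^\eta$, the function $\bar F$ is a polynomial of degree at most $(p-1)/2$.
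\end{lem}

\begin{proof}
Since $F^2=F_2$ on $\T^\eta$, the function $F$ is integral at $v$. We claim that $\sum_x\bar F(x)\bar F(s-x)=0$ for all $s\in\T^\eta$. If $\iota^*D\neq D$, this follows from Proposition~\ref{trace}, because $\bar\eta=1$ and $1+\eta$ is a unit at $v$. If $\iota^*D=D$, then the multiplier of $\cL\otimes\iota^*\cL$ is a constant times a character, by Lemma~\ref{exist}. The claim then follows because $p$ divides $|\T^\eta|$.

So $\bar F$ has square zero in the group algebra of $\T^\eta$ over the residue field $\mathbb F$. Let $\gamma$ generate the $p$-part of $\T^\eta$, let $p^r$ be its order, and put $X=[\gamma]-1$. The group algebra is a product of copies of $\mathbb F[X]/(X^{p^r})$, so $X^{(p^r+1)/2}$ divides $\bar F$. Hence $\bar F$ is killed by $(X^{p^{r-1}})^{(p+1)/2}$. This proves the lemma, since $X^{p^{r-1}}$ is the difference operator along a generator of $C$.
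\end{proof}

\begin{lem}\label{vanish}
For every fractional ideal $L$, the function $f_L$ vanishes on $\T_L^{\eta^2}$.
\end{lem}

\begin{proof}
Let $m$ be the maximum of $f_L(y)-f_L(y-d)$ over all $L$, all $y\in\T_L^{\eta^2}$ and all $d\in\T_L$ with $\eta d=-d$. It exists because the narrow class group is finite. Suppose that $m>0$, and choose $L,y,d$ that attain it. The divisor
\[
D=[-y]+[-\eta y]-[d-y]-[-d-\eta y]
\]
is elementary, $\eta$-invariant and supported on $\T^{\eta^2}$. Choose a bundle with divisor $D$ and a lift of $\eta$.

On $\T^{\eta^2}$ the function $\sum_uD(u)f_L(x-u)$ takes values in $[-2m,2m]$. As $f_L$ is $\eta$-invariant, on $\T^\eta$ this function equals $2\phi(x)$, where
\[
\phi(x)=f_L(x+y)-f_L(x+y-d).
\]
Note that $\phi(0)=m$. Scale the lift so that $F(0)=1$. Then \eqref{potential} for $\eta^2$ shows that $|F_2|_v\leq1$, and that $\bar F(x)\neq0$ exactly if $\phi(x)=m$. By Lemma~\ref{poly}, we have $\phi=m$ at no fewer than $(p+1)/2$ points of $C$.

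If $\phi$ took the value $-m$ on $C$, the same argument for $-D$ would show that it does so at $(p+1)/2$ points or more. This is impossible, so $\phi>-m$ on $C$. Hence $\sum_{x\in C}\phi(x)>m$. By \eqref{distribution} this sum is $f_{\p^{-1}L}(y)-f_{\p^{-1}L}(y-d)$, contradicting the choice of $m$.

Thus $m=0$, and \eqref{distribution} gives $f_{(1+\eta)^{-1}L}(y)=\NN(1+\eta)f_L(y)$ for $y\in\T_L^{\eta^2}$. Choosing $L$ and $y$ with $|f_L(y)|$ maximal proves the lemma.
\end{proof}

\subsection{The reciprocity law}

Fix $\eta$, an ideal $\ff\mid\eta-1$, and balanced divisors $D,E$ on $\ff^{-1}L/L$. For an integral ideal $\fc$ prime to $\eta-1$, projection identifies $\T_L^\eta$ with $\T_{\fc^{-1}L}^\eta$. By invariance under positive elements of $k$, the number $u(\fc)=\langle D,E\rangle_{\fc^{-1}L,\eta}$ depends only on the narrow ray class of $\fc$ modulo $\ff$.

\begin{prop}\label{recip}
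One has $u(1)\in k(\ff)$ and $\sigma_\fc u(1)=u(\fc)$.
\end{prop}

\begin{proof}
The balanced divisors on $\ff^{-1}L/L$ form the square of the augmentation ideal. They are therefore generated by elementary ones, and we may take $D$ elementary.

Let $p$ be a large prime with $p\cO_k=\p\p_2$, where $\p$ has degree one and $\p_2$ has degree two. Let $d$ be the order of $\eta$ modulo $\p$. As $p\nmid[\cO_k:\Z[\eta]]$, the class of $\eta$ modulo $\p_2$ does not lie in $\mathbb F_p$. So $\p_2\nmid\eta^d-1$. Moreover $d$ and $\NN(1+\eta^d)$ tend to infinity with $p$. Hence $\eta^d$ satisfies $(*)$ for every $v$ above $\p$.

By Lemma~\ref{vanish} we have $|u(\fc)|_v=1$ for all these $v$. A transcendental number can be given any absolute value, so $u(\fc)$ is algebraic.

Choose a bundle $\cL$ with divisor $D$ and a lift of $\eta$. By Lemma~\ref{vanish} we may scale the lift so that $|F_{2d}|_v=1$ everywhere. Lemma~\ref{poly} then applies to both $F_d$ and $F_d^{-1}$. On a coset of $C$, the product of the two polynomials has degree less than $p$ and is identically $1$. So $\bar F_d$ is constant on the cosets of $C$.

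The tensor product of the translates of $\cL$ by $C$ descends to a bundle on $\T_{\p^{-1}L}$, whose divisor is the image of $D$. Its multiplier at the image of $x\in\T_L^\eta$ is
\[
F(x)\prod_{y\in(C\setminus\{0\})/\eta^\Z}F_d(x+y)\equiv F(x)F_d(x)^{(p-1)/d}=F(x)^p\pmod v .
\]
The same argument for $\fc^{-1}L$ gives $u(\fc\p)\equiv u(\fc)^p\pmod v$.

Let $M/\Q$ be a finite Galois extension containing $k(\ff)$ and all $u(\fc)$. Suppose that $\sigma\in\Gal(M/k)$ is non-trivial on the normal closure of $k$. Infinitely many primes of $M$ have Frobenius $\sigma$ over $\Q$. Almost all of them lie above primes $\p$ of the above kind, and $\sigma_\p=\sigma$ on $k(\ff)$. So $\sigma u(\fc)-u(\fc\p)$ is a fixed number with infinitely many prime divisors, and hence is zero. Such elements $\sigma$ generate $\Gal(M/k)$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{C}}

By taking norms we may assume that $K=k(\ff)$, where $\ff$ has support $S$. Let $\eta=\eta_0^{n(\ff)}$ generate the positive units congruent to $1$ modulo $\ff$. Take $L=\ff$, so that $\cO_k/\ff\subseteq\T_L^\eta$.

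Let $I$ be the augmentation ideal of the group ring of the additive group $\cO_k/\ff$. Multiplication by $\alpha$ acts on this ring, and $I^j/I^{j+1}$ is a quotient of $\mathrm{Sym}^j\cO_k$. If $P_\alpha=\sum a_iX^i$, the Cayley--Hamilton theorem gives $\Theta=\sum a_i[\alpha^i]\in I^4$. We can thus write $\Theta=\sum_jE_j*[-1]D_j$ with balanced divisors $D_j,E_j$. Put
\[
u_\ff=\prod_j\langle D_j,E_j\rangle_{\ff,\eta}.
\]

By Proposition~\ref{recip} we have $u_\ff\in K$. Also $c=\sigma_\beta$ for a positive $\beta\equiv-1$ modulo $\eta-1$. Hence \eqref{odd} gives $u_\ff^{1+c}=\eta^{\Theta(0)}=1$.

Next, $Z_{\ff\fc^{-1}}(1,s)=\NN\fc^{\,s}(\zeta_S(\sigma_\fc,s)-\zeta_S(c\sigma_\fc,s))$. The $S$-truncated $L$-functions of even characters vanish to order at least two, so $Z'_{\ff\fc^{-1}}(1,0)=2\zeta_S'(\sigma_\fc,0)$. Propositions~\ref{limit} and~\ref{recip} now give
\[
\log|\sigma u_\ff|^2=-\sum_ia_i\,\zeta_S'(\sigma\sigma_\alpha^i,0)\qquad(\sigma\in G).
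\]
In view of \eqref{stark}, it remains to show that $u_\ff$ is a unit.

For a non-archimedean $v$ put $g_\ff(\sigma_\fc)=n(\ff)f_{\ff\fc^{-1}}(1)$. Then $\log|\sigma u_\ff|_v=\sum a_ig_\ff(\sigma\sigma_\alpha^i)$. Let $\q\nmid\alpha\ff$ be a prime, so that $\Gal(k(\ff\q)/K)\cong(\cO_k/\q)^\times/\langle\eta\rangle$. By \eqref{distribution}, the sum of $g_{\ff\q}$ over the lifts of $\sigma$ is $g_\ff(\sigma)-g_\ff(\sigma\sigma_\q^{-1})$. If $\sigma_\q=c$ on $K$, it follows that $u_\ff^2$ has the same valuations as the norm of $u_{\ff\q}$.

Let $\mathfrak l$ be a prime of $k$. Choose a positive generator $\pi$ of a non-trivial power of $\mathfrak l$ that is congruent to $1$ modulo the prime-to-$\mathfrak l$ part of $\ff$. For a large prime $\ell$, the field $k(\mu_\ell,\eta^{1/\ell},\pi^{1/\ell})$ has degree $\ell^2$ over $k(\mu_\ell)$ and is linearly disjoint from $K$ over $k$. So we can choose $\q$ such that $\sigma_\q=c$ on $K$, $\eta$ is an $\ell$-th power modulo $\q$, and $\pi$ is not.

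The local Artin symbol of $\pi$ at $\mathfrak l$ then lies in $\Gal(k(\ff\q)/K)$ and has order divisible by $\ell$. The inertia group at $\mathfrak l$ has order dividing $|(\cO_k/\ff)^\times|$, which is prime to $\ell$. Hence $\ell$ divides the residue degree in $k(\ff\q)/K$ of each prime $w\mid\mathfrak l$, and so $\ell$ divides $2\ord_wu_\ff$. As $\ell$ is arbitrarily large, $\ord_wu_\ff=0$.\qed

\section{Iwasawa theory with tame variables}\label{s5}

We return to the setting of \S\,\ref{s2}.

\subsection{Families}

Fix a non-principal ultrafilter on $\mathbb N$. Limits and the words `almost all $n$' refer to it. A \textit{varying prime} is a sequence $\q=(\q_n)$ of primes of $k$, up to equality for almost all $n$. Ordinary primes are constant sequences.

Put $\bG=\prod_nG_k$ and $\bG_0=\prod_nG_{k(\mu_{p^\infty})}$, regarded as abstract groups. Decomposition groups $\bG_\q$, inertia groups and Frobenius elements are formed componentwise. Taking limits gives a character $\cyc\colon\bG\to\Z_p^\times$.

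\begin{definition}
A \textit{family} $\cF=(K,\theta_1,\dots,\theta_d,\Sigma)$ consists of a totally imaginary finite abelian extension $K/k$, a finite non-empty set $\Sigma$ of varying primes, and sequences $\theta_i$ of continuous homomorphisms $\theta_{i,n}\colon\cG/\langle c\rangle\to\Z/p^{m_n}$ with $\lim m_n=\infty$. We require $K$ and the $\theta_{i,n}$ to be unramified at the primes outside $\Sigma_n$.
\end{definition}

Put $R=\Z_p[G]^-[[t_1,\dots,t_d]]$. This ring is reduced and Cohen--Macaulay of dimension $d+1$. It has the quotients $R_n=\Z_p[G]^-[(\Z/p^{m_n})^d]$, and every sequence $f_n\in R_n$ has a limit in $R$.

The characters $\psi_n(\sigma)=\sigma|_K\prod_i(1+t_i)^{\theta_{i,n}(\sigma)}$ have a limit $\psi\colon\bG\to R^\times$, and the $\theta_i$ have limits $\bG\to\Z_p$. We apply $\psi$ to elements of $\Z_p[\cG]$ by viewing them as constant sequences.

Let $K_n$ be the field cut out by $\psi_n$. Define $\cH_n=\cH_{K_n,\Sigma_n}\otimes_{\psi_n}R_n$ and $\lambda_n=\psi_n(\lambda_{K_n})\in\C_p\otimes R_n$, and put
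\[
\fI(\cF)=\{\lim f_n: f_n\in\Fitt_{R_n}(\cH_n)\}.
\]
A \textit{fraction} of $\cF$ is a pair $(f,g)=(\lim f_n,\lim f_n\lambda_n)$ in which $f_n$ and $f_n\lambda_n$ lie in $R_n$. We call $f$ its \textit{denominator}. Any two fractions satisfy
\begin{equation}\label{cross}
f_1g_2=f_2g_1 .
\end{equation}
We say that $\cF$ is \textit{regular} at a prime $\fP$ of $R$ if there is $\lambda_\fP\in R_\fP$ with $g=\lambda_\fP f$ for all fractions. By \eqref{cross}, it suffices to check this for one fraction whose denominator is a non-zero divisor in $R_\fP$.

We freely lower the $m_n$, keeping $\lim m_n=\infty$. This does not change $R$ or $\psi$, and it preserves all fractions and all elements of $\fI(\cF)$.

\begin{lem}\label{formal}
\begin{enumerate}
\item Every element of $\psi(\fb)\fI(\cF)$ is the denominator of a fraction.
\item Suppose that $\cF$ arises from $\cF'$ by shrinking the field and the set of primes and by omitting some variables. Then the projection $R'\to R$ maps fractions to fractions. The image of $\fI(\cF')$ contains $\fI(\cF)\prod_{\q\in\Sigma'\setminus\Sigma}(1-\psi(\Frob_\q))$.
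\item Let $\xi\colon R\to\overline\Q_p$ be a homomorphism that factors through almost all $R_n$, and suppose that $\chi=\xi\circ\psi_n$ is independent of $n$. Then $\xi(g)=\lambda(\chi)\xi(f)$ for all fractions. If $\chi$ is non-trivial on $\bG_\q$ for all $\q\in\Sigma$, then $\xi$ is non-zero on $\psi(\fb)\fI(\cF)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from Lemma~\ref{denom}\,(b), and (b) from (H2) and (H3). The first claim of (c) is clear. For the second, (H2) allows us to compute the $\xi$-quotient of $\cH_n$ over the fixed field $K_\chi$ cut out by $\chi$. In (H1) the class group is then bounded. The $\chi$-quotient of the divisor module is killed by $[K_\chi:k]$ and has boundedly many generators. So the $\xi$-quotient has bounded order, and $\xi(\fI(\cF))\neq0$. Now use Lemma~\ref{denom}\,(a).
\end{proof}

New variables are supplied by a form of the Grunwald--Wang theorem. By Sah's lemma, $H^1(k(\mu_{p^\infty})/k,\mu_{p^m})$ is killed by every $\cyc(\sigma)-1$. We fix a power $w$ of $p$ that kills these groups for all $m$.

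\begin{lem}\label{grunwald}
Let $\cF$ be a family with $S_p\subseteq\Sigma$, and let $\mathcal X$ be a generating subset of $\bG_0$. For each $\q\in\Sigma$ let local homomorphisms $\theta_{\q,n}\colon G_{k_{\q_n}}\to\Z/p^{m_n}$ be given. Then there are homomorphisms $\theta_n\colon\cG/\langle c\rangle\to\Z/p^{m_n}$ that restrict to $w\theta_{\q,n}$ at each $\q\in\Sigma$. They can be chosen to ramify outside $\Sigma$ only at finitely many varying primes $\mathfrak r$, each with $\psi(\Frob_{\mathfrak r})\in\psi(\mathcal X)$.
\end{lem}

\begin{proof}
The groups $H^1(\cO_{k,\Sigma_n},\mu_{p^{m_n}})$ have boundedly many generators. So there are finitely many $\rho_i\in\bG_0$ such that a class vanishing at all $\rho_{i,n}$ is trivial over $k(\mu_{p^\infty})$. Each $\rho_i$ is a word in $\mathcal X$, so we may take the $\rho_i$ in $\mathcal X$.

By Chebotarev's theorem there are primes $\mathfrak r_{i,n}\notin\Sigma_n$ whose Frobenius elements agree with $\rho_{i,n}$ on $K_n(\mu_{p^{m_n}})$ and on these classes. A class that is locally trivial at all $\mathfrak r_{i,n}$ is then killed by $w$. It is therefore orthogonal to $(w\theta_{\q,n})_\q$, extended by zero at the infinite places. Poitou--Tate duality now provides $\theta_n$.
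\end{proof}

\subsection{Selmer complexes}

Let $\cF$ be a family with $S_p\subseteq\Sigma$. For an $R_n$-module $N$ put $N^\dagger=N(\psi_n^{-1}\cyc)$. In the quadratic case consider the complex $\mathrm R\Gamma(\cO_{k,\Sigma_n},N^\dagger)$. In the cubic case consider its mapping fibre over $\tau_{\geq1}\mathrm R\Gamma(\R,N^\dagger)$. As $c$ acts trivially on $N^\dagger$, this truncation is $N\xrightarrow{2}N\xrightarrow{0}\cdots$, which is exact in $N$.

By the theorems of Poitou and Tate, the resulting complex has no cohomology above degree two. It is thus computed by $P_n\otimes N$, where $P_n$ is a minimal complex of finitely generated projective $R_n$-modules in degrees $0,1,2$. Tate's Euler characteristic formula gives $\operatorname{rk}P_n^1-\operatorname{rk}P_n^0-\operatorname{rk}P_n^2=1$. Also $H^1(P_n\otimes N)\subseteq H^1(\cO_{k,\Sigma_n},N^\dagger)$.

For finite $N$, global duality (see \cite[Ch.~5 and 6]{Ne}) identifies $\Hom_{R_n}(H^2(P_n),N)$ with $H^1$ of the mapping fibre of
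\begin{equation}\label{fibre}
\mathrm R\Gamma(\cO_{k,\Sigma_n},N(\psi_n))\to\bigoplus_{\q\in\Sigma}\mathrm R\Gamma(k_{\q_n},N(\psi_n)).
\end{equation}
No condition is imposed at the real place. By (H4) and duality over the totally imaginary field $K_n$, the module $\cH_n$ represents the same left exact functor. Hence $H^2(P_n)\cong\cH_n$.

The ranks of $P_n$ are bounded, because the residual characters are fixed and $|\Sigma_n|$ is bounded. Taking limits of matrices gives a complex $P=P_\Sigma$ over $R$ with
\[
\fI(\cF)=\Fitt_R(H^2(P)).
\]
For a finite $R$-module $N$ one has $P\otimes N=P_n\otimes N$ for almost all $n$.

Let $\fP$ be a prime of $R$, let $\kappa$ be its residue field, and let $\bar\psi\colon\bG\to\kappa^\times$ be the reduction of $\psi$. Assume that $\bar\psi(\bG_0)\neq1$. We pass to coefficients in $\kappa$ in three steps. We take the ultraproduct over $n$ for each finite quotient $N$ of $R/\fP$, then the inverse limit over $N$, and then the tensor product with $\kappa$. All cohomology groups in the first step have bounded order, so each step is exact.

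Applying this to cocycles gives $H^0(P\otimes\kappa)=0$ and an embedding
\[
W_\Sigma:=H^1(P\otimes\kappa)\subseteq H^1(\bG,\kappa(\bar\psi^{-1}\cyc)).
\]
In the same way, the kernels of \eqref{fibre} on $H^1$ give a space $W_\Sigma^*\subseteq H^1(\bG,\kappa(\bar\psi))$. The long exact sequence of \eqref{fibre} gives
\begin{equation}\label{dim}
\dim W_\Sigma-1=\dim H^2(P\otimes\kappa)=\dim W_\Sigma^*+|\{\q\in\Sigma:\bar\psi(\bG_\q)=1\}|.
\end{equation}
If $\Sigma\subseteq\Sigma'$, then $W_\Sigma$ consists of the classes in $W_{\Sigma'}$ that are unramified at the new primes. The space $W^*_{\Sigma'}$ is contained in $W^*_\Sigma$, and its classes are locally trivial at the new primes.

Finally, suppose given $\sigma\in\bG$ and finitely many of these cocycles. Each cocycle is a limit of continuous cocycles with finite coefficients. Applying Chebotarev's theorem for each $n$, with increasing precision, gives a varying prime outside any prescribed finite set whose Frobenius has the same values as $\sigma$ under $\psi$, $\cyc$ and the cocycles.

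\subsection{Removal of poles}

\begin{prop}\label{regular}
Let $\cF$ be a family with $S_p\subseteq\Sigma$, and let $\fP$ be a prime of $R$ of height one. Assume that
\begin{enumerate}[label=(\roman*)]
\item $\bar\psi$ has infinite order, and is non-trivial on $\bG_0$ and on $\bG_\q$ for every $\q\in\Sigma$;
\item $\psi(\fb)\not\subseteq\fP$, and $\fI(\cF)$ contains a non-zero divisor.
\end{enumerate}
Then $\cF$ is regular at $\fP$.
\end{prop}

\begin{proof}
\textit{Choice of primes.} Put $r=\dim W_\Sigma^*$, so that $\dim W_\Sigma=r+1$. Let $\mathbb H=\ker\bar\psi\cap\ker\cyc$. By Sah's lemma, a non-zero class in $W_\Sigma$ or $W_\Sigma^*$ restricts to a non-zero homomorphism $\mathbb H\to\kappa$. Its image is infinite. This is clear in characteristic zero, and in characteristic $p$ the image is stable under the values of a character of infinite order.

By a lemma of B.~H.~Neumann, no group is a finite union of subgroups of infinite index. So finitely many non-zero classes are simultaneously non-zero at some element of $\mathbb H$. We can therefore choose $\sigma_0,\dots,\sigma_r\in\mathbb H$ inductively with two properties. Evaluation at all of them is an isomorphism $W_\Sigma\to\kappa^{r+1}$, and evaluation at any $r$ of them is an isomorphism $W_\Sigma^*\to\kappa^r$.

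Replace them by Frobenius elements $\phi_j$ at distinct varying primes $\q_j\notin\Sigma$, and put $Q=\{\q_0,\dots,\q_r\}$. By \eqref{dim}, the space $W_{\Sigma\cup Q}$ has dimension $r+2$, whereas $W_{\Sigma\cup Q\setminus\{\q_j\}}=W_\Sigma$ for each $j$. So $W_{\Sigma\cup Q}$ has a basis $e_0,\dots,e_r,e_*$ with
\begin{equation}\label{basis}
e_i(\phi_j)=\delta_{ij},\quad e_i(\tau_j)=0,\quad e_*(\phi_j)=0,\quad e_*(\tau_j)\neq0,
\end{equation}
where $\tau_j$ generates tame inertia at $\q_j$.

\textit{New variables.} After lowering the $m_n$ we have $\NN\q_{j,n}\equiv1\bmod p^{m_n}$. We apply Lemma~\ref{grunwald} to $\Sigma\cup Q$ and $\mathcal X=\bG_0\setminus\ker\bar\psi$.

First we obtain a variable $y$ whose character is unramified at $Q$ and takes the value $w$ at every $\phi_j$. Adjoining it and its ramified primes to $\cF$ gives a family $\cF'$, with $\Sigma'\cap Q=\varnothing$.

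Next we obtain variables $x_0,\dots,x_r$, where the character of $x_i$ sends $\tau_j$ to $w\delta_{ij}$ and every $\phi_j$ to $0$. Adjoining these and their ramified primes gives a family $\cF''$.

Put $\fP'=(\fP,y)$ and $\fP''=(\fP,y,x_0,\dots,x_r)$. Every new prime outside $Q$ has $\bar\psi(\Frob)\neq1$. By \eqref{dim} we have $W_{\Sigma''}=W_{\Sigma\cup Q}$, and by duality localisation identifies $H^2(P''\otimes\kappa)$ with the sum of the local groups $H^2$ at $Q$.

\textit{The Fitting ideal.} We work in the local factor of $R''$ that belongs to $\fP$. The local Galois group at $\q_{j,n}$ acts through its maximal pro-$p$ quotient. This has generators $\tau_j,\phi_j$ and the single relation $\phi_j\tau_j\phi_j^{-1}=\tau_j^{\NN\q_{j,n}}$. As $\NN\q_{j,n}\to1$, the limit of the local cohomology complexes is the Koszul complex, with top differential
\[
e\longmapsto(\phi_j-1)e(\tau_j)-(\tau_j-1)e(\phi_j).
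\]
The limits of the localisation maps are chain maps from $P''$ to these complexes.

Extend scalars to $A=\kappa[[y,x_0,\dots,x_r]]$, the completion of $R''_{\fP''}/\fP R''_{\fP''}$. Then $\tau_j-1$ and $\phi_j-1$ act by $(1+x_j)^{-w}-1$ and $(1+y)^{-w}-1$. These are unit multiples of $x_j^b$ and $y^b$, where $b=w$ if $\kappa$ has characteristic $p$ and $b=1$ otherwise.

A minimal representative of $P''\otimes A$ has the form $A^{r+2}\to A^{r+1}$, and localisation at $Q$ is an isomorphism on its top term. Use this isomorphism and a lift of the basis \eqref{basis}. Up to non-zero constants in the entries and terms of degree greater than $b$, the matrix of the differential is then
\[
\begin{pmatrix}x_0^b&&&y^b\\&\ddots&&\vdots\\&&x_r^b&y^b\end{pmatrix}.
\]
Its maximal minors thus have initial forms proportional to $\prod_ix_i^b$ and $y^b\prod_{i\neq j}x_i^b$. These have no common factor, so $\fI(\cF'')A$ has height at least two.

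As $\fP R_\fP$ is the radical of a principal ideal, $\fI(\cF'')$ also has height at least two in the Cohen--Macaulay ring $R''_{\fP''}$. By (ii) and Lemma~\ref{formal}\,(a), there are two fractions whose denominators $f_1,f_2$ form a regular sequence there. By \eqref{cross}, $f_1$ divides $g_1$. Hence $\cF''$ is regular at $\fP''$.

\textit{Descent.} The Euler factors at the new primes outside $Q$ are units at the primes under consideration. Those at $Q$ are $1-\psi(\phi_j)(1+y)^w$, which are non-zero divisors in $R'$.

By (ii) and Lemma~\ref{formal}\,(b), some element of $\fI(\cF')$ maps to a non-zero divisor of $R_\fP$. It is then a non-zero divisor in $R'_{\fP'}$. By the same lemma, some element of $\fI(\cF'')$ maps to a non-zero divisor of $R'_{\fP'}$. After multiplication by an element of $\fb$ that is a unit at $\fP$, both are denominators. So regularity passes from $\cF''$ to $\cF'$, and from $\cF'$ to $\cF$.
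\end{proof}

\section{Proofs of Theorems~\ref{A} and~\ref{B}}\label{s6}

\subsection{Reduction to cyclotomic extensions}

\begin{prop}\label{reduction}
Suppose that $\lambda_F\in\Z_p[\Gal(F/k)]$ for all fields $F=k(\mu_{p^n})$. Then $\lambda_K^-$ is a unit of $\Z_p[G]^-$ for every totally imaginary finite abelian extension $K/k$.
\end{prop}

\begin{proof}
As $k$ has a complex place, it has a $\Z_p^2$-extension containing the cyclotomic $\Z_p$-extension. Let $\Gamma$ be its Galois group, and let $\theta_1,\theta_2$ be the reductions modulo $p^n$ of coordinates on $\Gamma$. Let $S$ consist of $S_p$ and the primes ramified in $K$. This defines a family $\cF_2=(K,\theta_1,\theta_2,S)$ with ring $R^{(2)}=\Z_p[G]^-[[\Gamma]]$.

Let $\chi$ be an odd character of $G$, and let $\xi$ run over the finite order characters of the cyclotomic quotient of $\Gamma$. For all but finitely many $\xi$, the character $\chi\xi$ is non-trivial on every decomposition group at $S$. By Lemma~\ref{formal}\,(c), the ideal $\psi(\fb)\fI(\cF_2)$ lies in no minimal prime. So it contains a non-zero divisor.

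\textit{A third variable.} Fix $\chi$, and call it \textit{cyclotomic} if it is trivial on $\bG_0$. Let $\mathcal X$ be the set of $\rho\in\bG_0$ that have non-trivial image in $\Gamma$ and, unless $\chi$ is cyclotomic, satisfy $\chi(\rho)\neq1$. Its complement is the union of a subgroup of infinite index and at most one further proper subgroup. By Neumann's lemma, subgroups of infinite index can be omitted from a finite covering. As no group is the union of two proper subgroups, $\mathcal X$ generates $\bG_0$.

Lemma~\ref{grunwald} gives $\theta_3$ that is unramified at $S$ and takes the value $w$ on every Frobenius element there. Let $\Sigma_0$ be the set of its ramified primes. After lowering the $m_n$, we may assume that the limit of $\theta_3$ is non-zero on the inertia group at each prime of $\Sigma_0$. The set $\Sigma_0$ is not empty, since otherwise $\theta_3$ would factor through the class group and have limit zero.

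Put $\cF_3=(K,\theta_1,\theta_2,\theta_3,S\cup\Sigma_0)$, with ring $R$. The Euler factors at $\Sigma_0$ are non-zero divisors in $R^{(2)}$. By Lemma~\ref{formal}\,(b), some $f\in\psi(\fb)\fI(\cF_3)$ maps to a non-zero divisor of $R^{(2)}$. It is then a non-zero divisor in $R$.

\textit{Regularity.} We claim that $\cF_3$ is regular at every prime $\fP$ of height one. If $p\notin\fP$, then $R_\fP$ is a localisation of the component of a single character $\chi_1$ of $G$. In this case we first replace $K$ by $K_{\chi_1}$, and remove from $S$ the primes outside $S_p$ at which $\chi_1$ is unramified. This does not change $R_\fP$ and maps fractions to fractions. The above construction of $f$ applies to the new family as well.

Now $R/\fP$ has dimension three. Suppose that $\sigma_1,\sigma_2\in\bG$ have independent images under $(\theta_1,\theta_2,\theta_3)$. Then $\bar\psi(\sigma_1)$ and $\bar\psi(\sigma_2)$ cannot both be roots of monic polynomials over $\Z_p$, for otherwise $R/\fP$ would have dimension at most two.

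The inertia groups above $p$ generate an open subgroup of $\Gamma$. Hence $\bar\psi$ has infinite order and, by Lemma~\ref{denom}\,(a), $\psi(\fb)\not\subseteq\fP$. The group $\bG_0$ and the groups $\bG_\q$ for $\q\in S_p\cup\Sigma_0$ have images of rank at least two in $\Z_p^3$, so $\bar\psi$ is non-trivial on them. For $\q\in S\setminus S_p$, it is non-trivial on Frobenius if $p\in\fP$, and on inertia if $p\notin\fP$. Proposition~\ref{regular} proves the claim.

Since $R$ is Cohen--Macaulay and $f$ is a non-zero divisor, there is $\lambda^{(3)}\in R$ with $g_1=\lambda^{(3)}f_1$ for all fractions $(f_1,g_1)$ of $\cF_3$. By the choice of $f$, its image $\lambda^{(2)}\in R^{(2)}$ has the same property for $\cF_2$. In particular $\lambda^{(2)}$ is independent of $\chi$. Let $\lambda^{(0)}\in\Z_p[G]^-$ be its constant term. We show that $\chi(\lambda^{(0)})=\lambda(\chi)$.

\textit{Non-cyclotomic $\chi$.} Let $\Sigma_\chi$ consist of $\Sigma_0$ and the primes ramified in $K_\chi$, and put $\cF_1=(K_\chi,\theta_3,\Sigma_\chi)$. By the choice of $\mathcal X$ and Lemma~\ref{formal}\,(c), $\cF_1$ has a fraction $(f_1,g_1)$ with $f_1\in\psi(\fb)\fI(\cF_1)$ and $\chi(f_1(0))\neq0$.

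The Euler factors at $S\setminus\Sigma_\chi$ are non-zero in the domain $\Z_p[\chi][[t_3]]$. By Lemma~\ref{formal}\,(b), some denominator of $\cF_3$ is thus non-zero in this domain. So $g_1=\lambda^{(3)}f_1$ holds there, by \eqref{cross}. Setting $t_3=0$ gives $\chi(\lambda^{(0)})=\lambda(\chi)$.

\textit{Cyclotomic $\chi$.} By hypothesis, the function $\xi\mapsto\lambda(\chi\xi)$ is given by a power series in one variable over $\Z_p[\chi]$. By Lemma~\ref{formal}\,(c), it agrees with the value of $\lambda^{(2)}$ at $(\chi,\xi)$ for all but finitely many $\xi$. By the Weierstrass preparation theorem the two agree at $\xi=1$ too.

Therefore $\lambda_K^-=\lambda^{(0)}$ lies in $\Z_p[G]^-$. Its norm is a unit, by \eqref{cnf} for $K$ and, in the cubic case, for $K^+$. Hence $\lambda_K^-$ is a unit.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}

If $k$ is imaginary quadratic, then $k(\mu_{p^n})$ is abelian over $\Q$. The eTNC holds for $k(\mu_{p^n})/\Q$ by \cite{BG} and \cite{Fl}, and hence for $k(\mu_{p^n})/k$. Proposition~\ref{reduction} proves (b).

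Let $k$ be complex cubic. By the same proposition, it suffices to prove the full eTNC for $k(\mu_m)/k$ for every $m$. The Galois group of this extension is $\Delta=\Gal(\Q(\mu_m)/\Q)$.

Let $N$ be the normal closure of $k$, let $k_0$ be its imaginary quadratic subfield, and let $\varrho$ be a cubic character of $\Gal(N/k_0)$. Then $\mathrm{Ind}_k^\Q1=1\oplus\mathrm{Ind}_{k_0}^\Q\varrho$. So, over $\Q$ and with coefficients extended to $\Q(\zeta_3)[\Delta]$, the motive $h^0(\Spec k(\mu_m))$ is a direct sum of two motives. The first comes from $h^0(\Spec\Q(\mu_m))$. The second comes from $h^0(\Spec N(\mu_m))$ by extension of coefficients along
\[
\Z[\Gal(N(\mu_m)/k_0)]\to\Z[\zeta_3][\Delta],\qquad\sigma\mapsto\varrho(\sigma)\,\sigma|_{\Q(\mu_m)} .
\]

The invariant whose vanishing is the eTNC is additive, independent of the choice of projective lattice, and compatible with extension of coefficients \cite[\S\S\,3--4]{BF01}. It vanishes for the first summand by \cite{BG} and \cite{Fl}, and for the second by (b). Thus $1\otimes\lambda_{k(\mu_m)}$ is a unit of $\Z[\zeta_3]\otimes\Z_p[\Delta]$. It follows that $\lambda_{k(\mu_m)}\in\Z_p[\Delta]^\times$.\qed

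\subsection{Proof of Theorem~\ref{B}}

For (a) we may take $m\geq3$. Put $F=k(\mu_m)$ and $G^+=\Gal(K^+/k)$. We have just seen that $\lambda_F$, and hence $\lambda_{K^+}$, is a unit of the $p$-adic group ring. The ring $\Z_p[G]$ is the fibre product of $\Z_p[G^+]$ and $\Z_p[G]^-$ over $\Z_p[G^+]/(2)$. So it suffices to show that $\lambda_{K^+}$ and $\lambda_K^-$ have the same image in the last ring.

By Theorem~\ref{A}, the element $\lambda_{KF}^-$ is integral. Its image can be computed through $K$, which gives the image of $\lambda_K^-$. It can also be computed through $F$, which gives the image of $\lambda_F$ and hence that of $\lambda_{K^+}$. This proves (a).

For (b), lift $\lambda_{K'}^-$ to a unit of $\Z_p[\Gal(K'/k)]$. This gives a basis of the determinant of $C_{K',S,T}$ that agrees with the zeta element at all odd characters.

The real place of $k$ is not split in $K$. Some finite prime ramifies in $K$, because $c=\sigma_{-1}$. Consequently, at even characters the order of vanishing exceeds the size of any set $V$ of places that split completely in $K$. So the even components of the Rubin--Stark elements for such $V$ vanish, as do those of the images of our basis under the projections of \cite[\S\,5]{BKS}.

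These images are therefore the Rubin--Stark elements of $K'$ and $K$. The proofs of \cite[Thms.~5.14 and 5.16]{BKS} use only the existence of a basis with this property. They give the $p$-parts of the two conjectures, for every $p$.\qed

\end{document}
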